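\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathbb K}
\newcommand{\F}{\mathbb F}
\newcommand{\Oo}{\mathcal O}
\newcommand{\Gr}{\operatorname{Graph}}
\newcommand{\alg}{\mathrm{alg}}

\begin{document}

\title{Global algebraic approximation in CR geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a CR version of the global approximation theorems of Lempert and of Coste, Ruiz and Shiota. Let $M\subset\C^N$ be a compact real-algebraic generic submanifold of constant orbit dimension, and let $f$ be a holomorphic map near $M$ whose graph over $M$ lies in a real-algebraic set. Then $f$ is the uniform limit, on a fixed neighborhood of $M$, of complex-algebraic maps with the same property, and finitely many jets of $f$ can be preserved. Consequently, two such submanifolds that are analytically CR equivalent are algebraically equivalent. The approximation theorem also holds along every compact subset of a real-algebraic hypersurface and, more generally, of a generic submanifold whose general CR orbit has codimension at most one. No convexity is assumed.
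\end{abstract}

\maketitle

\section{Introduction}

By Artin's theorem \cite{A69}, an analytic solution of a system of polynomial equations can be approximated at a point, in the Krull topology, by algebraic solutions. This theorem has been made global in two separate settings. Lempert \cite{L95} proved that holomorphic solutions near a holomorphically convex compact subset of an affine variety are uniform limits of complex-algebraic ones. Coste, Ruiz and Shiota \cite{CRS95} proved the corresponding result for real-analytic solutions on a compact Nash manifold.

A Cauchy--Riemann version of the local theorem was obtained by Mir \cite{M12}. In this paper we prove a Cauchy--Riemann version of the global ones. Let $M\subset\C^N$ be a real-algebraic submanifold and $K\subset M$ a compact set. Consider a real-algebraic set $S'\subset\C^N\times\C^{N'}$ and a holomorphic map $f$ from a neighborhood of $K$ to $\C^{N'}$ such that
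\begin{equation}\label{e:graph}
\Gr f\cap(M\times\C^{N'})\subset S'.
\end{equation}
We say that $M$ has the \emph{Nash--Artin approximation property along $K$} if, for all such $S'$ and $f$, every finite set $P\subset K$ and every integer $\ell$, there are a neighborhood $W$ of $K$ in $\C^N$ and complex-algebraic maps $f^\nu\colon W\to\C^{N'}$ that satisfy \eqref{e:graph}, agree with $f$ to order $\ell$ at the points of $P$, and converge to $f$ uniformly on $W$. For $K=\{p\}$ this strengthens the property introduced in \cite{M12}, in which the domains of the approximating maps may shrink to $p$.

Our hypotheses concern the CR orbits of $M$. Suppose that $M$ is generic, that is, $T_pM+iT_pM=\C^N$ for all $p\in M$. The \emph{CR orbit} at $p$ is the germ swept out by short piecewise smooth curves that start at $p$ and are tangent to the complex tangent bundle $T^cM$. One calls $M$ \emph{minimal} at $p$ if this orbit is open in $M$, and \emph{of constant orbit dimension} if the dimension of the orbit does not depend on $p$. When $M$ is connected, the least codimension in $M$ of a CR orbit is denoted by $c=c(M)$. It is attained off a proper real-algebraic subvariety. Our main results are the following two theorems.

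\begin{Thm}\label{t:compact}
Every compact real-algebraic generic submanifold $M\subset\C^N$ of constant orbit dimension has the Nash--Artin approximation property along $M$.
\end{Thm}

\begin{Thm}\label{t:all}
Let $M\subset\C^N$ be a connected real-algebraic generic submanifold. Assume that one of the following conditions holds:
\begin{enumerate}
\item[(i)] $c(M)\le1$;
\item[(ii)] there is a real-analytic submersion of $M$ into a manifold of dimension $c(M)$ whose differential vanishes on $T^cM$.
\end{enumerate}
Then $M$ has the Nash--Artin approximation property along every compact subset.
\end{Thm}

Condition (i) places no restriction on the exceptional orbits. The case $c=0$ is that of a submanifold which is minimal at some point, and in this case complex tangents may be allowed as well (Remark~\ref{r:singular}). Condition (ii) covers the deformations of minimal CR manifolds studied in \cite{LM10}.

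The two extreme cases of Theorem~\ref{t:all} are the classical ones. For $M=\C^N$ it gives Lempert's theorem for compact subsets of $\C^N$, and for $M=\R^N$ it gives the theorem of Coste, Ruiz and Shiota for compact subsets of $\R^N$; see also \cite{S84,DLS94,BP14} for the complex case. Those results do not apply to the intermediate cases, because the equations of $S'$ couple $f(Z)$ with $\bar f(\bar Z)$, and these two maps depend on different sets of variables. For such cases, the approximation results that we know of are local. They are due to Baouendi, Mir and Rothschild \cite{BMR02} and Meylan, Mir and Zaitsev \cite{MMZ03a,MMZ03b} under minimality assumptions, and to Mir \cite{M12} for constant orbit dimension. Some restriction on $M$ is necessary, as Rond's examples of surfaces with a complex tangent show \cite{R20,R25}.

The next two statements are global forms of Corollary~1.2 and Theorem~1.3 of \cite{M12}, the first for generic submanifolds.

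\begin{Cor}\label{c:sub}
Every connected real-algebraic generic submanifold $M\subset\C^N$ has a proper real-algebraic subvariety $\Sigma$ such that $M$ has the Nash--Artin approximation property along every compact subset of $M\setminus\Sigma$.
\end{Cor}

\begin{Cor}\label{c:hyp}
Every smooth real-algebraic hypersurface of $\C^N$ has the Nash--Artin approximation property along every compact subset.
\end{Cor}

Whether holomorphic equivalence implies algebraic equivalence has been studied for germs in \cite{BMR02,LM10,M12,R25}. For compact submanifolds we obtain the following answer.

\begin{Cor}\label{c:equiv}
Let $M,M'\subset\C^N$ be compact connected real-algebraic generic submanifolds. Assume that $M$ is of constant orbit dimension or that $c(M)\le 1$. Then every real-analytic CR diffeomorphism $M\to M'$ is a uniform limit of algebraic biholomorphisms that send a neighborhood of $M$ onto a neighborhood of $M'$, and $M$ onto $M'$.
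\end{Cor}

Since the approximation is global, it also applies to proper maps. No nondegeneracy of the target is needed.

\begin{Cor}\label{c:proper}
Let $D\subset\C^N$, $N\ge2$, be a bounded domain with smooth connected real-algebraic boundary, and let $D'=\{\rho<0\}\subset\C^{N'}$ with $\rho$ a real polynomial. Let $f$ be holomorphic near $\overline D$, with $f(D)\subset D'$, and suppose that $\rho\circ f$ vanishes on $\partial D$ with nonzero differential. Then $f$ is a uniform limit on $\overline D$ of algebraic proper maps $D\to D'$.
\end{Cor}

At a single point, our method allows the orbits to degenerate whatever the value of $c$.

\begin{Thm}\label{t:local}
Let $M\subset\C^N$ be a connected real-algebraic generic submanifold, $c=c(M)$ and $p\in M$. Suppose that there is a holomorphic germ $\varpi\colon(\C^N,p)\to(\C^c,0)$, real-valued on $M$, whose zero set has dimension $N-c$. Then $M$ has the Nash--Artin approximation property along $\{p\}$.
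\end{Thm}

Constant orbit dimension corresponds to the case where $\varpi$ is a submersion. An example in which it is not is $\operatorname{Im}w_1=|z|^2\operatorname{Re}w_1$, $\operatorname{Im}w_2=-|z|^2\operatorname{Re}w_2$ in $\C^3$, with $\varpi=w_1w_2$. Products of this example give every value of $c\geq 1$.

We now describe the proofs. The three theorems follow from one criterion, Theorem~\ref{t:crit}. It is stated in terms of \emph{first integrals}, that is, meromorphic functions that are real-valued on $M$. We first attach to $f$ a finite tuple $g$ of globally defined first integrals with the following property. A perturbation of $(g,f)$ still satisfies \eqref{e:graph}, provided that it preserves the \emph{complex} polynomial relations among $(Z,g,f)$ and that $g$ stays real on $M$. Here we use an algebraic dependence result of \cite{M12} at one point, and differential algebra to pass from local to global first integrals.

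The main difficulty is to keep $g$ real. The space of orbits need not be a manifold, and we have no algebraic model of it. We therefore map it to a Euclidean space by analytic first integrals, and treat the analytic equations of the image as additional unknowns. The equations of the envelope of holomorphy of a neighborhood of $K$ are treated as unknowns too. This leads to a polynomial system with nested unknowns on a polynomially convex set, which we solve by N\'eron desingularization. A rank argument at one point then shows that the approximation of $g$ is real.

We do not know whether our criterion is necessary. We also do not settle the case of an arbitrary compact subset of a submanifold of constant orbit dimension with $c\ge2$, nor the global problem for nongeneric CR submanifolds.

Section~\ref{s:prelim} contains the preliminaries and the nested approximation theorem. The tuple $g$ is constructed in Section~\ref{s:stab}, and the criterion is proved in Section~\ref{s:system}. The results stated above are derived in Section~\ref{s:final}.

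\section{Preliminaries}\label{s:prelim}

\subsection{Algebraic functions and a global nested approximation theorem}
A holomorphic or meromorphic function is \emph{algebraic} if, on each connected component of its domain, it is algebraic over the field of rational functions. For a compact set $Q\subset\C^m$, we write $\Oo(Q)$ for the ring of germs of holomorphic functions along $Q$. If $L\subset\R^k$ is compact, then $L$ is polynomially convex, and $\Oo_\R(L)\subset\Oo(L)$ denotes the ring of germs that are real on $\R^k$. Its elements are called \emph{real}.

Fix a finite set $P\subset Q$ and an integer $\ell$. A sequence $(\phi^\nu)$ \emph{approximates} $\phi\in\Oo(Q)$ if the $\phi^\nu$ are algebraic and holomorphic on one neighborhood of $Q$, converge to $\phi$ uniformly there, and agree with $\phi$ to order $\ell$ on $P$. We freely discard finitely many terms of a sequence. If $Q$ is polynomially convex, every $\phi\in\Oo(Q)$ is approximated by polynomials: apply the Oka--Weil theorem on a polynomially convex neighborhood, and correct the jets by interpolation. The polynomials can be taken real if $Q\subset\R^m$ and $\phi$ is real.

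We shall use general N\'eron desingularization.

\begin{Thm}[Popescu \cite{P86}]\label{t:popescu}
Let $R\to S$ be a regular homomorphism of Noetherian rings. Then every $R$-homomorphism from a finitely generated $R$-algebra to $S$ factors through a smooth $R$-algebra.
\end{Thm}

The following theorem is a global form of approximation on nested subrings. Its proof combines the method of \cite{L95,CRS95} with the usual two-step argument for nested conditions. Shiota \cite{Sh10} used a result of this kind for compact Nash manifolds.

\begin{Thm}\label{t:nested}
Let $L\subset\R^k_s$ and $Q\subset L\times\C^l_v$ be compact semialgebraic sets, with $Q$ polynomially convex in $\C^{k+l}$. Fix a finite set $P\subset Q$, whose projection to $L$ is used for functions of $s$, and an integer $\ell$. Let $b$ and $F$ be tuples of elements of $\Oo_\R(L)$ and $\Oo(Q)$ respectively, satisfying a finite system of complex polynomial equations
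\begin{equation}\label{e:nested}
\mathcal P\bigl(s,v,b(s),F(s,v)\bigr)=0.
\end{equation}
Then there are solutions $(b^\nu,F^\nu)$ of \eqref{e:nested} approximating $(b,F)$, with $b^\nu$ real and depending only on $s$.
\end{Thm}

We first record how smoothness will be used. Let $R[y]/(G)$ be a smooth $R$-algebra, where $y=(y_1,\dots,y_n)$ and $G$ is a column of polynomials. The surjection $R[y]/(G)^2\to R[y]/(G)$ has a section, of the form $y\mapsto y-\Lambda G$ for a matrix $\Lambda$ over $R[y]$. Taylor's formula gives
\begin{equation}\label{e:smooth}
G=G_y\Lambda G+\Theta(G,G),
\end{equation}
where $G_y$ is the Jacobian matrix and $\Theta$ is a vector-valued bilinear form over $R[y]$.

\begin{Lem}\label{l:perturb}
Let $Q$ be compact and polynomially convex. Suppose that $G,\Lambda,\Theta$ have entries in $\Oo(Q)[y]$ and satisfy \eqref{e:smooth}, and let $\sigma\in\Oo(Q)^n$ satisfy $G(\sigma)=0$. Let $(G^\nu,\Lambda^\nu,\Theta^\nu)$ be solutions of \eqref{e:smooth}, of bounded degree in $y$, whose coefficients approximate those of $(G,\Lambda,\Theta)$. Then $\sigma$ is approximated by maps $\sigma^\nu$ with $G^\nu(\sigma^\nu)=0$. If $Q$ lies in real space and all the data are real, the $\sigma^\nu$ can be taken real.
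\end{Lem}

\begin{proof}
Choose polynomial maps $\eta^\nu$ approximating $\sigma$, real in the real case, and consider the equation
\begin{equation}\label{e:implicit}
\Lambda^\nu(y)G^\nu(y)+\bigl(I-\Lambda^\nu(y)G^\nu_y(y)\bigr)(y-\eta^\nu)=0.
\end{equation}
The limiting equation has the solution $y=\sigma$, at which its derivative in $y$ is the identity. By the implicit function theorem, for large $\nu$ the equation \eqref{e:implicit} has a unique solution $\sigma^\nu$ close to $\sigma$ on a fixed neighborhood of $Q$. This solution is algebraic, converges to $\sigma$, has the same $\ell$-jets as $\sigma$ on $P$, and is real in the real case.

Differentiating \eqref{e:smooth} in $y$ shows that $G^\nu_y-G^\nu_y\Lambda^\nu G^\nu_y=O(|G^\nu|)$, uniformly in $\nu$ for bounded $y$. Multiplying \eqref{e:implicit} on the left by $G^\nu_y$ and using \eqref{e:smooth} again, we get
$$|G^\nu(\sigma^\nu)|\le C\,|G^\nu(\sigma^\nu)|\,\bigl(|G^\nu(\sigma^\nu)|+|\sigma^\nu-\eta^\nu|\bigr).$$
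The last factor tends to $0$ uniformly. Hence $G^\nu(\sigma^\nu)=0$ for large $\nu$.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{t:nested}}]
The rings $\Oo(L)$, $\Oo_\R(L)$ and $\Oo(Q)$ are Noetherian by Frisch's theorem \cite{F67}. Their maximal ideals correspond to points, and their completed local rings are the formal power series rings at these points. The coordinate derivations and the Jacobian criterion \cite[Theorem~102]{Mat80} show that $\Oo(L)$ is excellent, and hence so is $\Oo(L)[v]$. It follows that both homomorphisms
\begin{equation}\label{e:regular}
\Oo(L)[v]\to\Oo(Q),\qquad\R[s]\to\Oo_\R(L)
\end{equation}
are regular. Indeed, write either one as $R\to S$, and let $\mathfrak n\subset S$ be a maximal ideal with preimage $\mathfrak m$. Then $R_{\mathfrak m}\to\widehat{R_{\mathfrak m}}=\widehat{S_{\mathfrak n}}$ is regular and $S_{\mathfrak n}\to\widehat{S_{\mathfrak n}}$ is faithfully flat, so $R_{\mathfrak m}\to S_{\mathfrak n}$ is regular.

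Apply Theorem~\ref{t:popescu} to the first homomorphism. We obtain $G,\Lambda,\Theta$ over $\Oo(L)[v,y]$ satisfying \eqref{e:smooth}, a vector $\Xi$ and a matrix $H$ over the same ring, and a tuple $\sigma$ in $\Oo(Q)$, such that
\begin{equation}\label{e:factor}
\mathcal P(s,v,b,\Xi)=HG\quad\text{in }\Oo(L)[v,y],
\end{equation}
and such that $G(\sigma)=0$ and $\Xi(\sigma)=F$.

Only finitely many elements of $\Oo(L)$ occur as coefficients of $G,\Lambda,\Theta,\Xi,H$. Let $b_1$ be the tuple formed by $b$ and the real and imaginary parts of these coefficients. Comparing coefficients in $(v,y)$ turns \eqref{e:smooth} and \eqref{e:factor} into a finite system $\mathcal E(s,b_1)=0$ of real polynomial equations.

Now apply Theorem~\ref{t:popescu} to the second homomorphism in \eqref{e:regular} and to the system $\mathcal E$. Lemma~\ref{l:perturb}, used with a constant sequence of polynomial triples, gives real solutions $b_1^\nu$ of $\mathcal E$ approximating $b_1$. These define $b^\nu$ and $G^\nu,\Lambda^\nu,\Theta^\nu,\Xi^\nu,H^\nu$ satisfying \eqref{e:smooth} and \eqref{e:factor}. A second use of Lemma~\ref{l:perturb} gives $\sigma^\nu$ with $G^\nu(\sigma^\nu)=0$. We take $F^\nu=\Xi^\nu(\sigma^\nu)$.
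\end{proof}

We shall also use the elementary fact that a continuous section of a sheaf over a compact subset of $\C^m$ extends to a neighborhood of that subset.

\subsection{Generic real-algebraic submanifolds and CR orbits}\label{ss:orbits}
Let $M\subset\C^N$ be a connected real-algebraic generic submanifold of CR dimension $n$ and codimension $d$, so that $\dim M=N+n$, and let $c=c(M)$. Real-analytic CR functions on $M$ extend holomorphically, and a holomorphic function that vanishes on an open subset of $M$ vanishes near it.

Let $p_1\in M$ be a point whose orbit has codimension $c$. There are algebraic holomorphic coordinates $(z,w,u)\in\C^n\times\C^{d-c}\times\C^c$ centered at $p_1$ with the following properties (see \cite{BER96} and \cite[Lemma~2.7]{M12}). The map $u$ is real on $M$, its fibers in $M$ are the CR orbits near $p_1$, and $(z,w,u,\bar z)$ are coordinates on the complexification of $M$. We write $\K_1$ for the field of germs at $0$ of meromorphic functions of $u$.

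\begin{Pro}[Mir]\label{p:mir}
In the normal coordinates of \cite[Lemma~2.7]{M12}, let $\xi=(\xi_1,\dots,\xi_e)$ be holomorphic germs at $p_1$ that are algebraically independent over $\K_1(z,w)$. Then the germs on $M$ of the components of $z,w,\bar z,\xi,\bar\xi$ are algebraically independent over $\K_1$.
\end{Pro}

This is immediate if $d=0$ or $e=0$, and otherwise it is a special case of \cite[Proposition~3.7]{M12}. Indeed, after clearing denominators, a relation has finitely many coefficients $a(u)\in\C\{u\}$. Applied to the map $(\xi,a)$, the cited proposition makes $\xi$ algebraically dependent over a subfield of $\K_1(z,w)$.

\section{A stability property for the polynomial relations of a holomorphic map}\label{s:stab}

Throughout this section $M$ is as in \S\ref{ss:orbits}, $U\subset M$ is a connected open set, and $p_1\in U$.

\subsection{Global first integrals}
Let $\F$ be the field of meromorphic functions on $U$, meaning those that are locally quotients of complex-valued real-analytic functions. Let $\F_\alg\subset\F$ be the subfield of elements algebraic over $\C(Z,\bar Z)$. Using one affine chart of the Grassmannian, we obtain vector fields $L_1,\dots,L_n$ with coefficients in $\F_\alg$ that form a basis of $T^{0,1}M$ on a dense open subset of $U$.

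The derivations $L_j,\bar L_j$ act on $\F$, on $\F_\alg$, and on the field of meromorphic germs on $M$ at $p_1$. In the last field their constants form exactly $\K_1$, since their iterated brackets span the tangent spaces to the fibers of $u$. We denote by $\K$ and $\K_\alg$ the fields of constants of $\F$ and $\F_\alg$. Both are stable under conjugation.

Every $\kappa\in\K$ extends meromorphically to a neighborhood of $U$ in $\C^N$. To see this, note that near any point of $U$ the complexification of $M$ has coordinates $(Z,\chi)\in\C^N\times\C^n$, in which the $(0,1)$ vector fields are spanned by the $\partial/\partial\chi_j$. Thus $\kappa$ does not depend on $\chi$. The local extensions are unique, and they are algebraic if $\kappa\in\K_\alg$. The real elements of $\K$ are therefore the meromorphic functions near $U$ that are real on $U$. We call them \emph{first integrals}. Near $p_1$ they are functions of $u$, so any tuple of first integrals has generic rank at most $c$.

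\begin{Lem}\label{l:const}
\begin{enumerate}
\item[(i)] Elements of $\F$ that are algebraically independent over $\K$ remain so over $\K_1$. The same holds for $\F_\alg$ and $\K_\alg$.
\item[(ii)] There are algebraic first integrals $\pi=(\pi_1,\dots,\pi_c)$ on $U$ of generic rank $c$.
\end{enumerate}
\end{Lem}

\begin{proof}
(i) This is the classical linear disjointness of a differential field from the constants of an extension. Suppose that elements $\kappa_i\in\K_1$ are linearly independent over $\K$ but not over $\F$. Take a shortest relation $\sum a_i\kappa_i=0$ with $a_i\in\F$ and one coefficient equal to $1$. Applying $L_j$ or $\bar L_j$ gives a shorter relation, which must be trivial. Hence all the $a_i$ lie in $\K$, a contradiction. So $\F$ and $\K_1$ are linearly disjoint over $\K$, and (i) follows by considering monomials. The proof for $\F_\alg$ is the same.

(ii) The change of coordinates from $Z$ to $(z,w,u)$ is algebraic, so $Z$ has transcendence degree $N-c$ over $\K_1$. By (i), the same is true over $\K_\alg$. Thus $\K_\alg$ has transcendence degree at least $c$ over $\C$. Taking real and imaginary parts, we find $c$ real elements that are algebraically independent. Being algebraic functions, they have generically independent differentials.
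\end{proof}

\subsection{The stability property}

\begin{Pro}\label{p:stab}
Let $f$ be a holomorphic map from a connected neighborhood of $U$ to $\C^{N'}$. There are a tuple $g=(g_1,\dots,g_m)$ of first integrals on $U$, whose first $c$ components are $\pi$, and a dense open set $U_f\subset U$ on which $g$ is holomorphic, such that every $p\in U_f$ admits an $\epsilon>0$ with the following property.

Let $(\tilde g,\tilde f)$ be a holomorphic germ at $p$ whose value at $p$ is within $\epsilon$ of that of $(g,f)$. Suppose that $(Z,\tilde g,\tilde f)$ satisfies every complex polynomial relation satisfied by $(Z,g,f)$. Then:
\begin{enumerate}
\item[(i)] the first $c$ components of $\tilde g$ are equal to $\pi$;
\item[(ii)] if $\tilde g$ is real on $M$, every real polynomial that vanishes on the graph of $f$ over $U$ vanishes on the graph of $\tilde f$ over $M$ near $p$.
\end{enumerate}
If $c=0$, the tuple $g$ can be taken empty.
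\end{Pro}

\begin{proof}
Let $\xi=(\xi_1,\dots,\xi_e)$ be a maximal family of components of $f$ that are algebraically independent over $\K(Z)$. The other components are algebraic over $\K(Z,\xi)$, and finitely many elements of $\K$ occur in their equations. Let $g$ consist of $\pi$ and the real and imaginary parts of these elements. When $c=0$ we have $\K=\C$, and none are needed. Let $t=(t_1,\dots,t_q)$ be components of $g$ forming a transcendence basis of $\C(g)$ over $\C(\pi)$.

We claim that, in $\F$,
\begin{equation}\label{e:trdeg}
\operatorname{tr.deg}_\C\C(Z,\bar Z,t,\xi,\bar\xi)=\dim M+q+2e.
\end{equation}
Apply Lemma~\ref{l:const}(i) to $\xi$ together with a transcendence basis of $\K(Z)$ over $\K$ chosen among the $Z_j$. This shows that $\xi$ is algebraically independent over $\K_1(Z)$, and hence over $\K_1(z,w)$. By Proposition~\ref{p:mir}, the $N-c+n+2e$ germs $z,w,\bar z,\xi,\bar\xi$ are independent over $\K_1$. The $c+q$ elements $\pi,t$ of $\K_1$ are independent over $\C$. Since $\pi,z,w,\bar z$ are algebraic over $\C(Z,\bar Z)$, the left side of \eqref{e:trdeg} is at least $N+n+q+2e$. The opposite inequality is clear.

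Let $V\subset\C^{N+m+N'}$ be the Zariski closure of the graph of $(g,f)$. It is irreducible, with function field $\C(Z,g,f)$. By construction this field is algebraic over $\C(Z,t,\xi)$, and by \eqref{e:trdeg} the family $(Z,t,\xi)$ is a transcendence basis. Hence, off a proper subvariety $V'$, the variety $V$ is smooth and its projection to the corresponding coordinates is a local biholomorphism. Let $U_f$ be the set of $p\in U$ at which $g$ is holomorphic and $(p,g(p),f(p))\notin V'$. It is open and dense.

Fix $p\in U_f$. Near $(p,g(p),f(p))$, the variety $V$ is parametrized by an algebraic map
$$(Z,t',\xi')\mapsto\bigl(Z,\Phi_g(Z,t',\xi'),\Phi_f(Z,t',\xi')\bigr),$$
defined on a small polydisc centered at $(p,t(p),\xi(p))$. For small $\epsilon$, a germ as in the statement satisfies
$$\tilde g=\Phi_g(Z,\tilde t,\tilde\xi),\qquad\tilde f=\Phi_f(Z,\tilde t,\tilde\xi),$$
where $\tilde t,\tilde\xi$ are its components corresponding to $t,\xi$.

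For $j\le c$, the $j$th component of $\Phi_g$ satisfies the minimal equation of $\pi_j$, whose coefficients depend only on $Z$. By continuity this component does not depend on $(t',\xi')$, so it equals $\pi_j$. This proves (i).

Let $\rho$ be a real polynomial that vanishes on the graph of $f$ over $U$. Put
$$r(Z,t',\xi')=\rho\bigl(Z,\Phi_f(Z,t',\xi')\bigr)$$
on a connected neighborhood of $(p,t(p),\xi(p))$ in $M\times\R^q\times\C^e$, chosen independently of $\rho$. We take $\epsilon$ so small that $(p,\tilde t(p),\tilde\xi(p))$ lies in this neighborhood when $\tilde g$ is real on $M$. The function $r$ is real-analytic and algebraic, and it vanishes on the graph of $(t,\xi)$ over $M$.

Let $x$ be real-algebraic coordinates on $M$ at $p$. If $r\not\equiv0$, the constant term of its minimal equation is a nonzero polynomial in $(x,t',\xi',\bar\xi')$ that vanishes wherever $r$ does. This contradicts \eqref{e:trdeg}. Hence $r\equiv0$, and $\rho(Z,\tilde f(Z))=r(Z,\tilde t(Z),\tilde\xi(Z))=0$ on $M$ near $p$. This proves (ii).
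\end{proof}

\section{A polynomial system on the envelope of holomorphy}\label{s:system}

\subsection{A criterion for approximation}
Let $M$ be as in \S\ref{ss:orbits} and let $K\subset M$ be compact and connected. A first integral \emph{near $K$} is one defined on some connected neighborhood of $K$ in $M$.

\begin{Def}\label{d:regular}
We say that $M$ is \emph{regular along $K$} if, for every tuple $g=(g_1,\dots,g_m)$ of first integrals near $K$ of generic rank $c$, there are holomorphic first integrals $\beta=(\beta_1,\dots,\beta_k)$ near $K$, with $k\ge0$, and a finite tuple $E(s,x)$ of elements of $\Oo(\beta(K))[x_1,\dots,x_m]$ such that:
\begin{enumerate}
\item[(i)] $E(\beta,g)=0$ near $K$;
\item[(ii)] the Jacobian matrix $\partial E/\partial(s,x)$, evaluated at $(\beta,g)$, has generic rank at least $k+m-c$.
\end{enumerate}
\end{Def}

Thus the image of $(\beta,g)$, which has dimension $c$, is required to lie in an analytic set of the same dimension. This is a global counterpart of the regularity of analytic maps in the sense of Gabrielov. Neither $\beta$ nor $E$ is required to be algebraic.

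\begin{Thm}\label{t:crit}
If $M$ is regular along $K$, then $M$ has the Nash--Artin approximation property along $K$.
\end{Thm}

The rest of this section contains the proof. Let $f$, $S'$, $P$ and $\ell$ be given. Choose a connected neighborhood $U$ of $K$ in $M$ near which $f$ is defined. Let $g$ be given by Proposition~\ref{p:stab}, and let $\beta,E$ be given by Definition~\ref{d:regular}. Since $(\beta,g)$ is real on $M$, we may replace $E$ by its real and imaginary parts, and this does not lower the rank in (ii). So we assume that the coefficients of $E$ form a tuple $b$ in $\Oo_\R(\beta(K))$.

\subsection{Construction of the system}
Let $\Omega\subset\C^N$ be a connected neighborhood of $K$ on which $f$ and $\beta$ are holomorphic and $g$ is meromorphic. By a theorem of Kajiwara and Sakai \cite{KS67}, every meromorphic function on a domain in $\C^N$ is a quotient of holomorphic functions. Write $g=g'/g_0$ with $g'$ and $g_0\not\equiv0$ holomorphic on $\Omega$.

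The envelope of holomorphy of $\Omega$ is a connected Stein manifold spread over $\C^N$, and it has a closed embedding in a Euclidean space \cite[Chapter~V]{H90}. Let $h$ be the tuple formed by $\beta,g_0,g',f$ and the components of such an embedding. Then $(Z,h)$ identifies the envelope with a connected closed submanifold $X\subset\C^N_Z\times\C^{m'}_y$. The projection $X\to\C^N$ is a local biholomorphism, and the graph of $h$ over $\Omega$ is open in $X$. We denote by $s,x_0,x'$ the coordinates among the $y_j$ that correspond to $\beta,g_0,g'$.

Let $\Gamma\subset X$ be the graph of $h$ over $K$, and let $\widehat\Gamma$ be its polynomial hull. Since $X$ is the common zero set of a family of entire functions, $\widehat\Gamma\subset X$. Since $\beta(K)\subset\R^k$ is polynomially convex,
\begin{equation}\label{e:hull}
s(\widehat\Gamma)=\beta(K).
\end{equation}

Near each of its points, $X$ is a graph $y=\phi(Z)$. The germs $y-\phi(Z)$ fit together to give a holomorphic map $F$ from a neighborhood of $\widehat\Gamma$ to $\C^{m'}$. After shrinking this neighborhood, $F$ generates the ideal sheaf of $X$ there.

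For a large integer $\delta$, the tuple
$$E^\sharp=x_0^\delta\,E(s,x'/x_0)$$
is polynomial in $b(s)$, $x_0$ and $x'$. By \eqref{e:hull} it is holomorphic near $\widehat\Gamma$. The points of $\widehat\Gamma$ near which $E^\sharp|_X$ vanishes form an open and closed subset of $\widehat\Gamma$ containing $\Gamma$. By the Oka--Weil theorem, every nonempty open and closed subset of $\widehat\Gamma$ meets $\Gamma$. Hence $E^\sharp$ vanishes on $X$ near $\widehat\Gamma$.

Choose a compact semialgebraic set $L\subset\R^k$ that contains $\beta(K)$ and near which $b$ is defined. Choose a compact polynomial polyhedron containing $\widehat\Gamma$, so small that the preceding properties of $F$ and $E^\sharp$ hold near it. Let $Q$ be its intersection with $\{s\in L\}$. Then $Q$ is compact, semialgebraic and polynomially convex, and it contains $\Gamma$.

Let $R=(R_1,\dots,R_a)$ generate the ideal of polynomials vanishing on $X$. By Cartan's Theorem~B, there are matrices $A,B$ over $\Oo(Q)$ such that
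\begin{equation}\label{e:system}
R(Z,y)=AF,\qquad E^\sharp\bigl(b(s),x_0,x'\bigr)=BF.
\end{equation}
We regard \eqref{e:system} as a polynomial system in the real unknown $b$, which depends only on $s$, and in the unknowns $F,A,B$, which depend on all the variables.

\subsection{Proof of Theorem~\ref{t:crit}}
Apply Theorem~\ref{t:nested} to \eqref{e:system}, with the marked points $(p,h(p))$, $p\in P$. We obtain solutions $(b^\nu,F^\nu,A^\nu,B^\nu)$ approximating $(b,F,A,B)$. Let $E^\nu$ be the tuple obtained from $E$ by replacing $b$ with $b^\nu$.

Near $\Gamma$ we have $F(Z,y)=y-h(Z)$. By the implicit function theorem, there is a connected neighborhood $W\subset\Omega$ of $K$ on which, for large $\nu$, the equation
$$F^\nu(Z,h^\nu(Z))=0$$
defines algebraic maps $h^\nu$. They converge to $h$ uniformly and agree with it to order $\ell$ on $P$. We may assume that $W\cap M$ is connected and contained in $U$.

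Denote by $\beta^\nu,g_0^\nu,g'^{\,\nu},f^\nu$ the corresponding components of $h^\nu$, and put $g^\nu=g'^{\,\nu}/g_0^\nu$. By \eqref{e:system}, $(Z,h^\nu)$ satisfies all the polynomial relations of $(Z,h)$. Clearing denominators, we see that $(Z,g^\nu,f^\nu)$ satisfies all those of $(Z,g,f)$. The second equation in \eqref{e:system} gives
\begin{equation}\label{e:Enu}
E^\nu(\beta^\nu,g^\nu)=0.
\end{equation}
It remains to show that $f^\nu$ satisfies \eqref{e:graph} for large $\nu$.

Choose $p\in W\cap U_f$ such that $g_0(p)\ne0$, $d\pi(p)$ has rank $c$, and some $k+m-c$ components $E_*$ of $E$ have independent differentials at the real point $\omega=(\beta(p),g(p))$. By Proposition~\ref{p:stab}(i), the first $c$ components of $g^\nu$ are equal to $\pi$ near $p$ for large $\nu$.

Consider the map
$$\Psi(s,x)=\bigl(E_*(s,x),x_1,\dots,x_c\bigr)\in\C^{k+m}.$$
The kernel of $dE_*(\omega)$ has dimension $c$. It contains the image of $d(\beta,g)(p)$, which $(dx_1,\dots,dx_c)$ maps onto $\C^c$. Therefore $d\Psi(\omega)$ is invertible.

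It follows that, for large $\nu$, the maps $\Psi^\nu=(E^\nu_*,x_1,\dots,x_c)$ are injective on a fixed ball centered at $\omega$. They commute with complex conjugation, because $b^\nu$ is real. For $Z\in M$ near $p$, the point $(\beta^\nu(Z),g^\nu(Z))$ lies in this ball, and by \eqref{e:Enu}
$$\Psi^\nu\bigl(\beta^\nu(Z),g^\nu(Z)\bigr)=(0,\pi(Z))\in\R^{k+m}.$$
By injectivity, this point is equal to its conjugate. Thus $g^\nu$ is real on $M$ near $p$.

By Proposition~\ref{p:stab}(ii), the polynomials defining $S'$ vanish on the graph of $f^\nu$ over $M$ near $p$. Since $W\cap M$ is connected, they vanish on the whole graph over $W\cap M$. This proves Theorem~\ref{t:crit}.\qed

\begin{Rem}\label{r:singular}
Let $M$ be a connected real-algebraic submanifold, possibly with complex tangents, that is generic and minimal at some point. Then $M$ has the Nash--Artin approximation property along every compact subset. Indeed, we may reduce to a connected $K$ as in \S\ref{ss:all} below, and construct $W$ and $f^\nu$ as above with $g$, $\beta$ and $E$ empty. This construction makes no use of $M$. The points where $M$ is generic and minimal are dense, by analyticity. So Proposition~\ref{p:stab} applies, with $c=0$, to some open subset of $W\cap M$, and the identity principle concludes as before.
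\end{Rem}

\section{Proofs of the main results}\label{s:final}

\subsection{A sufficient condition for regularity}

\begin{Lem}\label{l:glue}
Let $K\subset M$ be compact and connected, and let $g$ and $\beta$ be tuples of first integrals near $K$, with $\beta$ holomorphic and of generic rank $c$. Suppose that for each $y\in\beta(K)$ we are given a germ $A_y$ of a complex-analytic set of pure dimension $c$ in $(\C^k,y)$, and a meromorphic map $\gamma_y$ on $A_y$, such that:
\begin{enumerate}
\item[(a)] a representative of $(A_y,\gamma_y)$ induces $(A_{y'},\gamma_{y'})$ at all $y'\in\beta(K)$ close to $y$;
\item[(b)] for $p\in K$, the germ of $\beta$ at $p$ takes its values in $A_{\beta(p)}$, and $g=\gamma_{\beta(p)}\circ\beta$.
\end{enumerate}
Then there is a tuple $E$ satisfying conditions {\rm(i)} and {\rm(ii)} of Definition~{\rm\ref{d:regular}}.
\end{Lem}

\begin{proof}
By (a), the germs glue to an analytic subset $A$ of a neighborhood of $\beta(K)$, of pure dimension $c$, with a meromorphic map $\gamma$ on it. We may take this neighborhood to be Stein. By (b), $\beta$ maps a connected neighborhood of $K$ into $A$. Since $\beta$ has generic rank $c$, there is a point $p$ in that neighborhood such that $A$ is smooth and $\gamma$ is holomorphic at $\beta(p)$.

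By Cartan's Theorem~A, there are $k-c$ holomorphic functions that vanish on $A$ and have independent differentials at $\beta(p)$. By Theorems~A and~B, applied to the coherent sheaf of denominators of $\gamma$ and to the ideal of $A$, there are holomorphic functions $b_0,\dots,b_m$ on the Stein neighborhood with $b_0(\beta(p))\ne0$ and $b_0\gamma_j=b_j$ on $A$. We take for $E$ the $k-c$ functions above together with the $b_0(s)x_j-b_j(s)$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:all}}\label{ss:all}
Given $K$ and $f$, enlarge $K$ inside the domain of $f$ to a compact subset of $M$ with finitely many components. These can be treated separately, so we assume that $K$ is connected. By Theorem~\ref{t:crit}, it suffices to prove regularity. Let $g$ be a tuple of first integrals of generic rank $c$, defined on a connected neighborhood $U$ of $K$. If $c=0$, the $g_j$ are constants $a_j$, and we take $k=0$ and $E_j=x_j-a_j$.

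\smallskip
{\sc First case.} Assume (ii), and let $\varpi\colon M\to B_0$ be the submersion. Near a point of maximal orbit dimension, the fibers of $\varpi$ are the orbits. By the identity principle, $g$ is killed by all vector fields tangent to the fibers. So near each $p\in U$ we have $g=\gamma_p\circ\varpi$ for a unique meromorphic germ $\gamma_p$ at $\varpi(p)$.

The \'etale space of germs of $m$-tuples of meromorphic functions on $B_0$ is Hausdorff and locally homeomorphic to $B_0$. The map $p\mapsto\gamma_p$ from $U$ to this space is continuous and open. Its image $B$ is therefore a connected, second countable real-analytic manifold of dimension $c$, and $g$ is the pullback of the tautological meromorphic map on $B$.

By Grauert's theorem \cite{G58}, $B$ embeds real-analytically in some $\R^k$. The composition $\beta\colon U\to B\subset\R^k$ is a real-analytic CR map of rank $c$, and so it extends to a tuple of holomorphic first integrals. Lemma~\ref{l:glue} applies, with $A_y$ the complexification of the germ $(B,y)$.

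\smallskip
{\sc Second case.} Assume that $c=1$ and that some $g_j$ has a point of indeterminacy $p\in K$. Resolve the indeterminacies of $g\colon(\C^N,p)\dashrightarrow(\mathbb P^1)^m$ by blowing up. We obtain a holomorphic map $\hat g$, of rank at most one, that is not constant on the fiber over $p$. This fiber is connected and projective, so it contains an irreducible compact curve $C$ on which $\hat g$ is not constant.

By the rank theorem, $\hat g$ maps a neighborhood of a general point of $C$ into the algebraic curve $\hat g(C)$. Hence $\C(g)$ has transcendence degree one. Say that $g_1$ is not constant. We take $k=0$, and for $E$ the minimal equations of $g_2,\dots,g_m$ over $\C(g_1)$.

\smallskip
{\sc Third case.} Assume that $c=1$ and that no $g_j$ has a point of indeterminacy on $K$. Then $g$ is a holomorphic map to $(\mathbb P^1)^m$ near $K$, and it sends $M$ to real points. Let $\beta$ be formed by the holomorphic first integrals
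$$\frac{2g_j}{1+g_j^2},\qquad\frac{1-g_j^2}{1+g_j^2},\qquad 1\le j\le m.$$
Then $\beta$ has generic rank one, and $g=\gamma\circ\beta$ for a rational map $\gamma$.

The germ of $\beta$ at any point $p$ takes its values in a unique irreducible curve germ $C_p$. Indeed, let $\Delta$ be a small disc through $p$ on which $\beta$ is not constant, and let $C_p$ be the image of the germ $(\Delta,p)$. By the rank theorem, $\beta$ maps a neighborhood of a general point of $\Delta$ into $\beta(\Delta)$. The identity principle does the rest.

For $y\in\beta(K)$, let $A_y$ be the union of the $C_p$ over $p\in K\cap\beta^{-1}(y)$. On this compact fiber $C_p$ is locally constant, so the union is finite. Now let $y'\in\beta(K)\setminus\{y\}$ be close to $y$. Every $p'\in K\cap\beta^{-1}(y')$ is close to the fiber over $y$, so $C_{p'}$ is contained in the germ at $y'$ of a representative of $A_y$. That germ is a smooth curve, and hence it equals $A_{y'}$. Thus Lemma~\ref{l:glue} applies, with $\gamma_y$ the restriction of $\gamma$. This completes the proof.\qed

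\subsection{Proof of Theorem~\ref{t:compact}}
We may assume that $M$ is connected. By \S\ref{ss:orbits}, the CR orbits are the local leaves of a real-analytic foliation of codimension $c$ with algebraic foliation charts. A function is called \emph{basic} if it is constant on the leaves. Real-valued, real-analytic basic functions are the same as holomorphic first integrals near $M$. We prove in three steps that $M$ is regular along $M$.

\smallskip
{\sc Step 1.} \emph{The leaves are compact and have finite holonomy.}
The plaques are real-algebraic. By the identity principle, a leaf $O$ therefore lies in a real-algebraic set $S$ with $\dim S=\dim O$. In a semialgebraic foliation box, the parameters of the plaques contained in $S$ form a semialgebraic set of dimension at most zero, which is finite. Thus $O$ meets each box in finitely many plaques. So $O$ is closed, and hence compact.

Let $u$ be an algebraic transverse coordinate at a point of $O$. The algebraic first integrals of Lemma~\ref{l:const}(ii), taken on $U=M$, induce a meromorphic germ $\pi(u)$ that is invariant under holonomy. Each $u_j$ satisfies a polynomial equation over $\C(\pi(u))$. The $j$th component of a holonomy germ satisfies the same equation, which has finitely many roots in the field of meromorphic germs. Hence the holonomy group $H$ of $O$ is finite.

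By the Reeb stability theorem \cite[Section~2.3]{MM03}, $O$ has a saturated neighborhood of the form
\begin{equation}\label{e:reeb}
(\widetilde O\times T)/H.
\end{equation}
Here $\widetilde O\to O$ is the holonomy covering, $T\subset\R^c$ is a ball on which $H$ acts linearly and effectively, and the leaves are the images of the $\widetilde O\times\{\tau\}$. The identification is real-analytic if one uses a real-analytic tubular neighborhood of $O$. In particular, the leaf space is compact and Hausdorff.

\smallskip
{\sc Step 2.} \emph{Real-analytic basic functions are $C^\infty$-dense in the smooth basic functions.}
For $\phi\in C^\infty(M)$, define $\mathcal A\phi$ on a leaf as the integral of $\phi$ over that leaf, with respect to Euclidean volume, multiplied by the order of its holonomy group. In the model \eqref{e:reeb}, $\mathcal A\phi(\tau)$ is the integral over $\widetilde O\times\{\tau\}$. Hence $\mathcal A$ is continuous in the $C^\infty$ topology and preserves real-analyticity. A smooth basic function $\psi$ satisfies $\psi=\mathcal A\psi/\mathcal A1$. If polynomials $\phi_\nu$ converge to $\psi$ in $C^\infty(M)$, then the real-analytic basic functions $\mathcal A\phi_\nu/\mathcal A1$ converge to $\psi$ as well.

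\smallskip
{\sc Step 3.} \emph{Embedding the leaf space.}
In the model \eqref{e:reeb}, let $\mathfrak m$ be the maximal ideal of $\C\{\tau\}^H$, the local ring of the quotient $\C^c/H$ at $0$. The space $\mathfrak m/\mathfrak m^2$ is spanned by finitely many real invariant polynomials, and the class of an element in it depends only on a finite jet. Multiply these polynomials by a basic cutoff function and apply Step~2. We obtain real-analytic basic functions on $M$ which, after subtracting their values on $O$, still span $\mathfrak m/\mathfrak m^2$. They embed a neighborhood of $0$ in $\C^c/H$. At a nearby real point $\tau$, the germ of $\C^c/H$ is the quotient attached to the leaf through $\tau$.

By compactness, one finite tuple $\beta$ has this embedding property at every leaf. It is then locally injective on the leaf space. The pairs of distinct leaves that it fails to separate form a compact set. So, by Step~2, we can add finitely many components to make $\beta$ injective on the leaf space.

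For $y=\beta(O)$, let $A_y$ be the image of the germ $(\C^c/H,0)$. Let $g$ be any tuple of first integrals on $M$. It induces an $H$-invariant meromorphic germ on the transversal, and hence a meromorphic map $\gamma_y$ on $A_y$. Condition (b) of Lemma~\ref{l:glue} holds by construction. Since $\beta$ is a homeomorphism from the leaf space onto $\beta(M)$, the points of $\beta(M)$ near $y$ come from real points $\tau$ near $0$. This gives condition (a). Thus $M$ is regular along $M$, and Theorem~\ref{t:crit} applies.\qed

\subsection{Proof of Theorem~\ref{t:local}}
We may assume that $c\ge1$. Let $g$ be a tuple of first integrals near $p$. The map $\varpi$ has generic rank $c$, so
$$dg_j\wedge d\varpi_1\wedge\dots\wedge d\varpi_c=0.$$
Choose a $c$-dimensional complex affine subspace $\Delta$ through $p$ on which $\varpi$ is a finite germ and which is not contained in the polar set of $g$. Then $g_j|_\Delta$ is algebraic over the field of meromorphic germs in $\varpi$. Let $E_j\in\C\{s\}[x_j]$ be its minimal equation.

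Near a general point of $\Delta$, the map $\varpi|_\Delta$ is a local biholomorphism and $g_j$ is a function of $\varpi$. Therefore $E_j(\varpi,g_j)=0$ on an open subset of $\C^N$, and hence near $p$. By minimality, $(\partial E_j/\partial x_j)(\varpi,g_j)\not\equiv0$. So Definition~\ref{d:regular} is satisfied with $\beta=\varpi$ and $k=c$, and Theorem~\ref{t:crit} applies.\qed

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~{\rm\ref{c:sub}}]
Take $\pi$ from Lemma~\ref{l:const}(ii) with $U=M$. Its poles, and the zeros of a nonzero $c\times c$ minor of its Jacobian matrix, lie in the zero set of a nonzero polynomial. Let $\Sigma$ be the intersection of this zero set with $M$. On each component of $M\setminus\Sigma$, the map $\pi$ satisfies condition (ii) of Theorem~\ref{t:all}.
\end{proof}

\begin{proof}[Proof of Corollary~{\rm\ref{c:hyp}}]
Each component of a hypersurface is generic and has $c\le1$.
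\end{proof}

\begin{proof}[Proof of Corollary~{\rm\ref{c:equiv}}]
The given diffeomorphism extends to a biholomorphism $f$ between neighborhoods of $M$ and $M'$. Let $S$ be the real Zariski closure of $M'$. Apply Theorem~\ref{t:compact} or Theorem~\ref{t:all} with $S'=\C^N\times S$.

Since $\dim S=\dim M'$, the sets $S$ and $M'$ coincide near some point of $M'$. So for large $\nu$, the map $f^\nu$ sends a nonempty open subset of $M$ into $M'$. The squared distance to $M'$ is real-analytic near $M'$, and the identity principle gives $f^\nu(M)\subset M'$. Finally, $f^\nu\to f$ with all derivatives near the compact set $M$. For large $\nu$, therefore, $f^\nu$ is biholomorphic on a neighborhood of $M$ and maps $M$ onto $M'$.
\end{proof}

\begin{proof}[Proof of Corollary~{\rm\ref{c:proper}}]
Apply Corollary~\ref{c:hyp} along $\partial D$, with $S'=\C^N\times\{\rho=0\}$. By Hartogs' theorem, the maps $f^\nu$ extend to a fixed neighborhood of $\overline D$. The extensions are algebraic, and they converge to $f$ by the maximum principle. The functions $\rho\circ f^\nu$ vanish on $\partial D$ and converge to $\rho\circ f$ in $C^1(\overline D)$. Hence they are negative on $D$ for large $\nu$, and $f^\nu\colon D\to D'$ is proper.
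\end{proof}

\end{document}
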